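\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\hh}{\hat h}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\din}{\deg^{\mathrm{in}}}
\newcommand{\dout}{\deg^{\mathrm{out}}}

\title{Points of Bounded Height on Abelian Varieties\\ over Abelian Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over a number field $K$. Baker and Silverman showed that the canonical height is bounded away from zero on the non-torsion points of $A(K^{\ab})$. We study the stronger Northcott property, that there are only finitely many points of bounded height modulo torsion. We prove it for every $A$ over every abelian extension in which the ramification indices are bounded on a set of primes with $\sum \log N\p/N\p=\infty$. This includes all $\Z_p$-extensions, all abelian extensions ramified at finitely many primes, and the maximal abelian pro-$p$ extension. We also show that $A$ has only finitely many points of bounded height over all the fields $K(\mu_n)$ with $\varphi(n)\ge\delta n$ taken together. The analogous statements for the multiplicative group are false. We do not settle the case of $K^{\ab}$ itself.
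\end{abstract}

\section{Introduction}

Northcott's theorem says that an abelian variety $A$ over a number field $K$ has only finitely many $K$-points of bounded canonical height $\hh$. A basic problem is to decide over which infinite extensions $F/K$ this remains true. For the Weil height of algebraic numbers the problem was raised by Bombieri and Zannier \cite{BZ}, and for elliptic curves it was studied by Mello and Sha \cite{MS}. A survey can be found in \cite{Wid}.

We are concerned with abelian extensions. Here Baker and Silverman \cite{BS} proved that $\hh$ has a positive lower bound on the non-torsion points of $A(K^{\ab})$. Much less is known above this lower bound. Bombieri and Zannier proved finiteness when $\mathrm{Gal}(F/K)$ has finite exponent. They also gave a lower bound for the limit inferior of the height, as a sum over the primes of finite local degree. Bounds of this type for $\hh$ are due to Baker and Petsche \cite{BP} and Kala \cite{Kala}. None of these results gives finiteness over $K(\mu_{p^\infty})$, where all finite primes have infinite local degree. For elliptic curves over $\Q$, the group of points over $\Q(\mu_{p^\infty})$ is finitely generated by the theorems of Kato \cite{Kato} and Rohrlich \cite{Roh}. For general $A$, Mazur's question \cite{Maz} on finite generation over the cyclotomic $\Z_p$-extension is open. Mello and Sha \cite[Theorem 1.21]{MS} showed that an elliptic curve has finitely many points whose coordinates are cyclotomic integers with bounded conjugates. That hypothesis is much stronger than bounded height, since it makes the coordinates sums of boundedly many roots of unity.

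We will show that $A(F)$ has only finitely many points of bounded height modulo torsion, for every $A$ and every abelian extension $F/K$ with enough primes of bounded ramification. Nothing is assumed about residue degrees, and the primes in question may have density zero. In particular this solves the problem for every $\Z_p$-extension. Since the argument is uniform in $F$, it also gives finiteness over all cyclotomic fields of prime power conductor at once. It does not cover the whole of $K^{\ab}$.

Section~\ref{sec:main} has the precise statements and a description of the argument. In Section~\ref{sec:ineq} we prove a lower bound for the height of points that satisfy congruences. Section~\ref{sec:frob} applies this bound to Frobenius elements and contains the proofs of the main results. Section~\ref{sec:sharp} gives examples that limit possible generalizations.

\section{Main Results and Proof Sketch}\label{sec:main}

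Throughout, $A$ has dimension $g\ge1$ and $\hh$ is attached to a symmetric ample line bundle $\Theta$ defined over $K$. A set of points is \emph{finite modulo torsion} if its image in $A(\bar K)\otimes\Q$ is finite.

\begin{theorem}\label{thm:field}
Let $F/K$ be an abelian extension. Suppose that its ramification indices are bounded on a set $\Sigma$ of primes of $K$ with
\[
\sum_{\p\in\Sigma}\frac{\log N\p}{N\p}=\infty .
\]
Then for every $B$ the set $\{P\in A(F):\hh(P)\le B\}$ is finite modulo torsion.
\end{theorem}

The hypothesis holds if only finitely many primes ramify. It also holds for the maximal abelian pro-$p$ extension of $K$. Indeed, take $k$ with $\mu_{p^k}\not\subset K$. The primes $\p\nmid p$ with $N\p\not\equiv1 \pmod{p^k}$ have positive density, and their ramification indices are less than $p^k$ by local class field theory.

The idea of the proof is the following. Suppose we have infinitely many points of bounded height. As in \cite{BS}, we can arrange that they reduce to zero at all places above one fixed prime $\fl$. We attach to each point $P$ a tuple of its conjugates under products of Frobenius elements $\sigma_\p$. These tuples are dense in a subvariety $X$ of a power of $A$, and every real linear combination of the conjugates has both a height and a degree on $X$.

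Write $q=N\p$. The pair $(P,\sigma_\p P)$ lies on the graph of the Frobenius endomorphism modulo $\p$. If a fixed proportion of the reduction of $X$ lies off this graph, then $\p$ contributes about $(\log q)/q$ to the height. The sum of these numbers diverges, so for some large $\p$ nearly all of the reduction lies on the graph. The characteristic polynomial of Frobenius then expresses $P$, up to an error of small degree, as a real combination of $\sigma_\p P,\dots,\sigma_\p^{2g}P$ whose height is $O(1/q)$. This is incompatible with the congruence at $\fl$.

We have no control over the dimension, degree or height of $X$, so all estimates must be independent of them. Only finitely many primes are used for each $B$, and this gives a uniform result.

\begin{theorem}\label{thm:main}
For all but finitely many primes $\fl$ of $K$ there is a constant $C=C(A,K,\Theta,\fl)$ with the following property. Let $B\ge1$ and let $S$ be a finite set of primes that contains $\fl$ and satisfies
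\[
\sum_{\p\in S}\frac{\log N\p}{N\p}\ge CB .
\]
Let $K^S$ be the maximal abelian extension of $K$ that is unramified at the primes in $S$. Then $\{P\in A(K^S):\hh(P)\le B\}$ is finite modulo torsion.
\end{theorem}

We can therefore let the field vary in a family whose compositum is all of $K^{\ab}$.

\begin{theorem}\label{thm:family}
Let $B,t>0$. The set of $P\in A(K^{\ab})$ such that $\hh(P)\le B$ and
\[
\sum_{\p\text{ ramified in }K(P)}\frac1{N\p}\le t
\]
is finite modulo torsion.
\end{theorem}

\begin{corollary}\label{cor:cyc}
Let $B,\delta>0$. The union of the groups $A(K(\mu_n))$ over all $n$ with $\varphi(n)\ge\delta n$ contains only finitely many points with $\hh\le B$.
\end{corollary}

The integers excluded by this corollary have upper density $O(\delta)$. So for each $B$, the $n$ for which $A(K(\mu_n))$ contains a point of height at most $B$ that occurs for no smaller $n$ form a set of density zero.

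\section{A Height Inequality}\label{sec:ineq}

We bound heights from below by showing that a determinant is highly divisible at several primes. This device goes back to Dobrowolski \cite{Dob} and Cantor and Straus \cite{CS}, and it also underlies Salberger's determinant method \cite{Sal}. We measure the divisibility by filtering a space of sections, as Corvaja and Zannier do in \cite{CZ}.

Replacing $\Theta$ by a power, we assume that it embeds $A$ in $\mathbb{P}^r$, with $0$ going to $(1:0:\dots:0)$. The absolute logarithmic Weil height $h$ satisfies $|h-\hh|\le c_0$ for a constant $c_0$. A prime $\p$ is \emph{good} if the closure $\mathcal A$ of $A$ in $\mathbb{P}^r$ over the local ring at $\p$ is an abelian scheme. All but finitely many primes are good. We put
\[
\lambda_\p=\frac{\log N\p}{[K:\Q]} .
\]

We write line bundles additively. A vector $f\in\Z^n$ defines a homomorphism $A^n\to A$, and we call the standard basis vectors \emph{coordinates}. By the theorem of the cube, $\Theta_f=f^*\Theta$ is quadratic in $f$. Hence it extends to a quadratic function on $\R^n$ whose values are nef real classes. The same holds on the reduction at a good prime. A class $L=\sum_j\Theta_{f_j}$ is \emph{positive} if the finitely many $f_j$ span $\R^n$. Positive classes are ample.

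Let $X\subset A^n$ be an integral closed $K$-subvariety of dimension $d\ge1$. Let $(\xi_i)$ be a sequence of bounded height in $X(\bar K)$ which is \emph{generic}, meaning that each proper closed $K$-subvariety of $X$ contains $\xi_i$ for only finitely many $i$. Extending $\hh$ to a quadratic form on $A(\bar K)\otimes\R$, we set
\[
\eta(f)=\sup_i\hh(f(\xi_i)),\qquad \eta(L)=\sup_i\sum_j\hh(f_j(\xi_i)).
\]
For a positive class $L$ we define
\[
\deg_L(M)=d\,\frac{L^{d-1}\cdot M\cdot X}{L^d\cdot X},\qquad \deg_L(f)=\deg_L(\Theta_f),
\]
and we drop the subscript when $L$ is understood. The function $f\mapsto\deg(f)$ is a positive semidefinite quadratic form. It is positive at every coordinate that takes infinitely many values on $X(\bar K)$.

\begin{lemma}\label{lem:geom}
Let $L$ be positive.
\begin{itemize}
\item[(a)] If $a>0$ and $L-a\Theta_f$ is nef, then $\deg(f)\le g/a$.
\item[(b)] If $M$ is nef, then $(L+M)^d\cdot X\le e^{\deg(M)}\,(L^d\cdot X)$.
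\item[(c)] If $L$ is a line bundle and $D$ is a globally generated line bundle, then
\[
h^0(X,mL-kD)\ge\Big(1-\frac km\big(\deg(D)+o(1)\big)\Big)h^0(X,mL)
\]
as $m\to\infty$, uniformly in $k\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The polynomial $V(t)=(L-a\Theta_f+t\Theta_f)^d\cdot X$ has nonnegative coefficients. Its degree is at most $g$, because $\Theta_f^{g+1}$ is numerically zero for rational $f$, and hence for real $f$. So $a\deg(f)=aV'(a)/V(a)\le g$.

(b) By continuity we may take $M$ ample. The numbers $L^{d-j}\cdot M^j\cdot X$ are log-concave in $j$, by the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} on the mutually conjugate geometric components of $X$. So they are at most $(\deg(M)/d)^j(L^d\cdot X)$, and the binomial theorem gives the claim.

(c) This is the usual proof of Siu's inequality \cite[Theorem 2.2.15]{Laz}. Let $E$ be the divisor of a nonzero section of $D$ on $X$. Restricting to $E$ repeatedly gives
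\[
h^0(X,mL-kD)\ge h^0(X,mL)-\sum_{j=0}^{k-1}h^0(E,mL-jD).
\]
Some section of $D$ vanishes at no associated point of $E$. Multiplication by its powers shows that each term of the sum is at most $h^0(E,mL)$. By asymptotic Riemann--Roch, this equals $m^{-1}(\deg(D)+o(1))h^0(X,mL)$.
\end{proof}

Let $\p$ be a good prime with uniformizer $\varpi$. A \emph{congruence} at $\p$ is a finite set of multihomogeneous forms on $(\mathbb{P}^r)^n$, with integer coefficients and a common multidegree, such that each form $s$ satisfies
\[
|s(\xi_i)|_v\le|\varpi|_v
\]
for all $i$ and all places $v$ of $\bar K$ above $\p$. Here the homogeneous coordinates in each factor are scaled to have maximum absolute value $1$. The conjugates of the $\xi_i$ over $K$ then satisfy the same condition. The forms are sections of a globally generated line bundle $D_\p$, which we call the \emph{class} of the congruence.

Let $\mathcal X$ be the closure of $X$ in $\mathcal A^n$. We write the cycle of its special fibre as $X^{\mathrm{in}}+X^{\mathrm{out}}$, where $X^{\mathrm{in}}$ consists of the components on which all the forms vanish, with their multiplicities. Replacing $X$ by these two cycles in the numerator of $\deg(f)$ gives positive semidefinite quadratic forms $\din_\p$ and $\dout_\p$. Intersection numbers are preserved under specialization, so
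\[
\deg=\din_\p+\dout_\p .
\]

In the next two statements $L$ is a positive class, and we are given one congruence at each prime $\p$ in a finite set of good primes. We also choose numbers $\delta_\p>0$ with $\delta_\p\ge\deg_L(D_\p)$.

\begin{proposition}\label{prop:det}
Put $\theta_\p=(L^d\cdot X^{\mathrm{out}})/(L^d\cdot X)$, where $X^{\mathrm{out}}$ is taken at $\p$. Then
\[
\sum_\p\lambda_\p\frac{\theta_\p^2}{2\delta_\p}\le\eta(L).
\]
\end{proposition}

\begin{proof}
First suppose that $L=\sum_{j=1}^J\Theta_{f_j}$, where the $f_j$ are integer vectors and include all coordinates. The $f_j$ and the Segre map give a projective embedding $\phi$ of $A^n$ with hyperplane bundle $L$, and $\phi$ extends to $\mathcal A^n$ at each good prime. For large $m$ we can choose monomials $s_1,\dots,s_N$ of degree $m$ that form a basis of $H^0(X,mL)$. The conjugates of the $\xi_i$ are Zariski dense in $X_{\bar K}$, so among them there are points $z_1,\dots,z_N$ with
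\[
\Delta=\det\big(s_a(\phi(z_b))\big)\ne0 .
\]
We fix homogeneous coordinates for each $\phi(z_b)$, and let $\|\phi(z_b)\|_v$ be their largest absolute value at $v$. Then $|\Delta|_v\le\prod_b\|\phi(z_b)\|_v^m$ at each finite place. At infinite places the same holds with an extra factor $N!$.

We improve this bound at the places above one of the given primes $\p$, and omit the subscript $\p$ while doing so. Let $\mathcal O$ be the valuation ring of the maximal unramified extension of $K_\p$. We regard $\mathcal X$ as a flat scheme over $\mathcal O$, with special fibre $\mathcal X_0$. The residue field is infinite, so some $\mathcal O$-linear combination $s$ of the forms in the congruence vanishes identically on no component of $X^{\mathrm{out}}$. Put $\Lambda_k=H^0(\mathcal X,mL-kD)$. We have a filtration
\[
\Lambda_0\supset s\Lambda_1\supset s^2\Lambda_2\supset\cdots,
\]
and we let $r_k$ be the dimension of the image of $s^k\Lambda_k$ in $\Lambda_0/\varpi\Lambda_0$.

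Let $\mathcal G\subset\mathcal O_{\mathcal X_0}$ be the coherent subsheaf of sections killed by a power of $s$. By flatness $\Lambda_k/\varpi\Lambda_k$ embeds in $H^0(\mathcal X_0,mL-kD)$. Therefore
\[
r_k\ge h^0(X,mL-kD)-h^0(\mathcal G(mL-kD)).
\]
As in Lemma~\ref{lem:geom}(c), we have $h^0(\mathcal G(mL-kD))\le h^0(\mathcal G(mL))$. The sheaf $\mathcal G$ is zero at the generic points of $X^{\mathrm{out}}$, so $h^0(\mathcal G(mL))\le(1-\theta+o(1))N$. Lemma~\ref{lem:geom}(c) now gives $r_k\ge(\theta-k\delta/m-o(1))N$, uniformly for $k\le\theta m/\delta$. Hence
\[
\nu:=\sum_{1\le k\le\theta m/\delta}r_k\ge mN\Big(\frac{\theta^2}{2\delta}-o(1)\Big).
\]

Choose a basis of $\Lambda_0$ that has $r_k$ members in $s^k\Lambda_k$ for each such $k$, by lifting a basis adapted to the flag modulo $\varpi$. At a place $v$ above $\p$, every $z_b$ extends to an integral point of $\mathcal X$. The value there of a member of $s^k\Lambda_k$ is divisible by $\varpi^k$. Since the $s_a$ are $\mathcal O$-linear combinations of our basis, we get
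\[
|\Delta|_v\le|\varpi|_v^{\nu}\prod_b\|\phi(z_b)\|_v^m .
\]

The product formula gives $\sum_\p\lambda_\p\nu_\p\le m\sum_bh(\phi(z_b))+N\log N$. We have $h(\phi(z_b))\le\eta(L)+Jc_0$ and $\log N=o(m)$. Dividing by $mN$ and letting $m\to\infty$, we obtain
\begin{equation}\label{eq:weil}
\sum_\p\lambda_\p\frac{\theta_\p^2}{2\delta_\p}\le\eta(L)+Jc_0 .
\end{equation}

Now let $L=\sum_j\Theta_{f_j}$ be any positive class. Let $L_t$ be the class defined by the integer vectors $\lfloor tf_j\rfloor$ together with all the coordinates. As $t\to\infty$ we have $t^{-2}L_t\to L$ and $t^{-2}\eta(L_t)\to\eta(L)$. We apply \eqref{eq:weil} to $L_t$, with $\theta_\p+o(1)$ in place of $\theta_\p$ and $t^{-2}(\delta_\p+o(1))$ in place of $\delta_\p$. The number of vectors does not depend on $t$, so the last term disappears when we divide by $t^2$ and take the limit.
\end{proof}

We will use the proposition in the following form, which singles out one vector $f$.

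\begin{corollary}\label{cor:ineq}
Let $c=2e^4$. If $f\in\R^n$ and $\deg(f)>0$, then
\[
\sum_\p\lambda_\p\frac{\dout_\p(f)^2}{\delta_\p\deg(f)}\le c\,\big(\eta(f)+\deg(f)\,\eta(L)\big).
\]
\end{corollary}

\begin{proof}
Put $t=1/\deg(f)$ and $L'=L+t\Theta_f$. By Lemma~\ref{lem:geom}(b), $L'^d\cdot X\le e\,(L^d\cdot X)$. Keeping one term in the binomial expansion of $L'^d\cdot X^{\mathrm{out}}$, we get
\[
\frac{L'^d\cdot X^{\mathrm{out}}}{L'^d\cdot X}\ge\frac{t\,\dout_\p(f)}{e}.
\]
The same lemma gives
\[
\frac d{\delta_\p}\,L'^{d-1}\cdot D_\p\cdot X\le(L'+D_\p/\delta_\p)^d\cdot X\le e^2(L^d\cdot X)\le e^2(L'^d\cdot X),
\]
so $\deg_{L'}(D_\p)\le e^2\delta_\p$. Finally $\eta(L')\le\eta(L)+t\eta(f)$. We apply Proposition~\ref{prop:det} to $L'$ and divide by $t$.
\end{proof}

\section{Frobenius Elements and the Height Inequality}\label{sec:frob}

Let $S$ be a finite set of primes, and let $\sigma_\p\in\mathrm{Gal}(K^S/K)$ be the Frobenius element of $\p\in S$. The \emph{weight} of $\p$ is $\lambda_\p/N\p$, and $W(S')$ denotes the total weight of a set $S'$.

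For a good prime $\p$ of norm $q$, let $\pi$ be the Frobenius endomorphism of the reduction of $A$. It raises homogeneous coordinates to the power $q$, so $\pi^*\Theta=q\Theta$. Let $\chi_\p(T)=\sum_{j=0}^{2g}a_jT^j\in\Z[T]$ be its characteristic polynomial. By Weil's theorems \cite[\S\S19, 21]{Mum}, the roots of $\chi_\p$ have absolute value $\sqrt q$, and
\begin{equation}\label{eq:chi}
\chi_\p(\pi)=0,\qquad a_0=q^g,\qquad |a_j|\le\binom{2g}{j}q^{g-j/2}.
\end{equation}

In the next two lemmas $(\xi_i)$ is a sequence in $A^n(K^S)$ that is generic in $X$. We assume that every coordinate $x$ takes infinitely many values on the sequence and has $\eta(x)\le H$.

For coordinates $x,y$ and a good prime $\p\in S$, we write $y=\sigma_\p x$ if $y(\xi_i)=\sigma_\p(x(\xi_i))$ for all $i$. Let $X_a$ and $Y_a$ be the homogeneous coordinates on these two factors. The extension $K^S/K$ is unramified at $\p$, and $\sigma_\p$ is the Frobenius element at \emph{every} place above $\p$. Hence the forms
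\begin{equation}\label{eq:frob}
X_a^qY_b-X_b^qY_a
\end{equation}
are a congruence at $\p$, of class $q\Theta_x+\Theta_y$. On any component of the special fibre where they all vanish, we have $y=\pi\circ x$ and so $\Theta_y=q\Theta_x$.

The first lemma says that most Frobenius elements multiply the degree by at least roughly $N\p$.

\begin{lemma}\label{lem:slow}
Let $L$ be positive and $0<\varepsilon<1$. Let $S'\subset S$ consist of good primes, and let $x$ and $y_\p=\sigma_\p x$ $(\p\in S')$ be coordinates. If $\deg(y_\p)\le(1-\varepsilon)N\p\,\deg(x)$ for all $\p\in S'$, then
\[
W(S')\le2c\,\varepsilon^{-2}\big(H+\deg(x)\,\eta(L)\big).
\]
\end{lemma}

\begin{proof}
We use the congruence \eqref{eq:frob} at each $\p\in S'$. Then
\[
\din_\p(x)=\din_\p(y_\p)/N\p\le(1-\varepsilon)\deg(x),
\]
so $\dout_\p(x)\ge\varepsilon\deg(x)$. Apply Corollary~\ref{cor:ineq} with $f=x$ and $\delta_\p=2N\p\,\deg(x)$.
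\end{proof}

The second lemma will let us make the term $\deg(x)\eta(L)$ as small as we like.

\begin{lemma}\label{lem:half}
Let $S'\subset S$ consist of good primes, with
\[
W(S')>8c(2g+1)H\qquad\text{and}\qquad\sum_{\p\in S'}\frac1{N\p}\le\frac1{8g}.
\]
Let $x$ and $y_\p=\sigma_\p x$ $(\p\in S')$ be distinct coordinates. Then for every positive class $L$,
\[
\deg_L(x)\le\tfrac12\max_{\p\in S'}\deg_L(y_\p).
\]
\end{lemma}

\begin{proof}
Let $X'$ be the projection of $X$ to the factors $x$ and $y_\p$. The projected sequence is generic in $X'$. On $X'$ we use the positive class
\[
L'=\Theta_x+4g\sum_{\p\in S'}\frac{\Theta_{y_\p}}{N\p}.
\]
We have $\eta(L')\le2H$. By Lemma~\ref{lem:geom}(a), $\deg_{L'}(x)\le g$ and $\deg_{L'}(y_\p)\le N\p/4$. If $\deg_{L'}(x)\ge1/2$, then Lemma~\ref{lem:slow} with $\varepsilon=1/2$ gives $W(S')\le8c(H+2gH)$, contrary to our assumption.

So $\deg_{L'}(2\Theta_x)<1$. By Lemma~\ref{lem:geom}(c), a positive multiple of $L'-2\Theta_x$ has a nonzero section on $X'$. This pulls back to a nonzero section on $X$. Intersecting its divisor with $L^{d-1}$ gives
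\[
\deg_L(x)\le4g\sum_{\p\in S'}\frac{\deg_L(y_\p)}{N\p}\le\tfrac12\max_{\p\in S'}\deg_L(y_\p).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\fl$ be any good prime. Suppose that $P_1,P_2,\ldots\in A(K^S)$ have height at most $B$ and are distinct modulo torsion. We will get a contradiction if $C$ is large.

\medskip\noindent\emph{Step 1: a congruence at $\fl$.}
Following \cite[\S4]{BS}, put $Q_i=\chi_\fl(\sigma_\fl)P_i$. By \eqref{eq:chi}, the $Q_i$ and all their conjugates reduce to $0$ at every place above $\fl$. Every point is fixed by a power of $\sigma_\fl$, and $\chi_\fl(T)$ is coprime to each $T^k-1$. So $\chi_\fl(\sigma_\fl)$ is injective on $A(K^S)\otimes\Q$, and the $Q_i$ are distinct. The triangle inequality for $\hh^{1/2}$ gives
\[
\hh(Q_i)\le H:=\big(1+\sqrt{N\fl}\,\big)^{4g}B .
\]

\medskip\noindent\emph{Step 2: the choice of primes.}
Fix $\varepsilon\in(0,1/2)$, depending only on $g$, such that
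\begin{equation}\label{eq:eps}
(1-\varepsilon)^{-2g-1}\le1+\frac1{9\cdot16^g}.
\end{equation}
Put
\[
\kappa=\min\Big(1,\frac{\lambda_\fl}{13c}\Big),\qquad
W_0=\frac{4c(2g+1)H}{\varepsilon^2},\qquad
\lambda_0=\max\Big(16gW_0,\frac{16^gH}{\kappa}\Big).
\]
By Mertens' theorem for $K$, the primes that are not good or have $\lambda_\p<\lambda_0$ have total weight at most $\lambda_0+O(1)$. Both $W_0$ and $\lambda_0$ are $O(B)$, with constants depending only on $A,K,\Theta,\fl$. Each prime has weight at most $1\le W_0$. So if $C$ is large, there is a set $S'\subset S$ of good primes, all with $\lambda_\p\ge\lambda_0$, such that
\[
W_0<W(S')\le2W_0 .
\]
Then $\sum_{\p\in S'}1/N\p\le2W_0/\lambda_0\le1/(8g)$, and $S'$ satisfies the hypotheses of Lemma~\ref{lem:half}.

\medskip\noindent\emph{Step 3: a grid of conjugates.}
For a positive integer $k$ consider the grids
\[
\Omega_0=\{0,\dots,2g\}^{S'}\subset\Omega=\{0,\dots,2g+k\}^{S'} .
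\]
Since $|\Omega|$ is a polynomial in $k$, we can fix $k$ with $g2^{-k}|\Omega|H\le\kappa$. For $\omega\in\Omega$ put $\sigma^\omega=\prod_\p\sigma_\p^{\omega_\p}$, and let
\[
\xi_i=(\sigma^\omega Q_i)_{\omega\in\Omega}\in A^\Omega(K^S).
\]
Let $X$ be minimal among the reduced closed $K$-subschemes that contain infinitely many $\xi_i$, and keep only the $\xi_i$ that lie on it. Then $X$ is integral of positive dimension, and the sequence is generic in $X$. Each coordinate $x_\omega$ takes infinitely many values, because the $Q_i$ are distinct.

From now on $L=\sum_{\omega\in\Omega}\Theta_{x_\omega}$. We have $\eta(L)\le|\Omega|H$, and $\deg(x_\omega)\le g$ by Lemma~\ref{lem:geom}(a). Starting from any $\omega\in\Omega_0$, we can apply Lemma~\ref{lem:half} $k$ times without leaving $\Omega$. This gives $\deg(x_\omega)\le g2^{-k}$, so
\begin{equation}\label{eq:small}
\deg(x_\omega)\,\eta(L)\le\kappa\le H\qquad(\omega\in\Omega_0).
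\end{equation}

\medskip\noindent\emph{Step 4: a path with no slow step.}
A \emph{step} in direction $\p$ goes from a point $\omega\in\Omega_0$ to the point $\omega'\in\Omega_0$ obtained by increasing $\omega_\p$ by one. We give it the weight of $\p$, and call it \emph{slow} if $\deg(x_{\omega'})\le(1-\varepsilon)N\p\,\deg(x_\omega)$. By Lemma~\ref{lem:slow} and \eqref{eq:small}, the slow steps from any one point have total weight at most $4c\varepsilon^{-2}H=W_0/(2g+1)$.

For each $\p\in S'$, the grid $\Omega_0$ splits into $|\Omega_0|/(2g+1)$ paths of $2g$ steps in direction $\p$. If all these paths, in all directions, contained a slow step, then the slow steps would have total weight at least $W(S')|\Omega_0|/(2g+1)$. This is impossible because $W(S')>W_0$.

So there are a prime $\p\in S'$, of norm $q$, and coordinates $u_0,\dots,u_{2g}$ indexed by points of $\Omega_0$, with $u_{j+1}=\sigma_\p u_j$ and $\deg(u_{j+1})\ge(1-\varepsilon)q\deg(u_j)$. The real vectors $w_j=q^{-j/2}u_j$ then satisfy
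\begin{equation}\label{eq:chain}
\deg(w_j)\le(1-\varepsilon)^{-2g}\deg(w_{2g})\le2\deg(w_{2g}).
\end{equation}

\medskip\noindent\emph{Step 5: the characteristic polynomial at $\p$.}
Take the forms \eqref{eq:frob} for all the pairs $(u_j,u_{j+1})$. Multiplying each by all monomials of the complementary multidegree, we get a single congruence at $\p$ with the same zero set and with class
\[
D=\sum_{j=0}^{2g}q^{2g-j}\Theta_{u_j}=q^{2g}\sum_{j=0}^{2g}\Theta_{w_j}.
\]
By \eqref{eq:chain}, $\deg(D)\le2(2g+1)\deg(u_{2g})$. Corollary~\ref{cor:ineq} for the vector $u_{2g}$ and the single prime $\p$, together with \eqref{eq:small}, gives
\[
\Big(\frac{\dout_\p(u_{2g})}{\deg(u_{2g})}\Big)^2\le\frac{4c(2g+1)H}{\lambda_\p}=\frac{\varepsilon^2W_0}{\lambda_\p}\le\varepsilon^2 .
\]

On the components of $X^{\mathrm{in}}$ we have $u_j=\pi^j\circ u_0$. So $\din_\p(w_j)$ has the same value $\alpha$ for all $j$, and we have just shown that $\alpha\ge(1-\varepsilon)\deg(w_{2g})$. Also $\alpha\le\deg(u_0)$. By \eqref{eq:chain} and \eqref{eq:eps},
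\begin{equation}\label{eq:out}
\dout_\p(w_j)=\deg(w_j)-\alpha\le\frac{\deg(u_0)}{9\cdot16^g}\qquad(0\le j\le2g).
\end{equation}

With $a_j$ the coefficients of $\chi_\p$, put
\[
f=q^{-g}\sum_{j=0}^{2g}a_ju_j=\sum_{j=0}^{2g}b_jw_j .
\]
By \eqref{eq:chi}, $b_0=1$ and $\sum_j|b_j|\le4^g$. The homomorphism $q^gf$ vanishes on the components of $X^{\mathrm{in}}$, because $\chi_\p(\pi)=0$. So $\din_\p(f)=0$, and the triangle inequality for $(\dout_\p)^{1/2}$ together with \eqref{eq:out} gives
\begin{equation}\label{eq:f}
\deg(f)=\dout_\p(f)\le\tfrac19\deg(u_0).
\end{equation}
Let $\rho=u_0-f=-\sum_{j\ge1}b_jw_j$. By \eqref{eq:f},
\begin{equation}\label{eq:rho}
\tfrac49\deg(u_0)\le\deg(\rho)\le\tfrac{16}9\deg(u_0).
\end{equation}
On the other hand $\eta(w_j)\le H/q$ for $j\ge1$, and $q\ge\lambda_\p\ge\lambda_0$. Therefore
\[
\eta(\rho)\le16^gH/q\le\kappa .
\]

\medskip\noindent\emph{Step 6: the contradiction at $\fl$.}
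The points $u_0(\xi_i)$ reduce to $(1:0:\dots:0)$ at every place above $\fl$, and $\fl$ is unramified in $K^S$. So the linear forms $X_1,\dots,X_r$ on the factor $u_0$ are a congruence at $\fl$ of class $\Theta_{u_0}$. For this congruence $\din_\fl(u_0)=0$. Since $\din_\fl$ is positive semidefinite, \eqref{eq:f} and \eqref{eq:rho} give
\[
\din_\fl(\rho)=\din_\fl(f)\le\deg(f)\le\tfrac14\deg(\rho).
\]
We apply Corollary~\ref{cor:ineq} to $\rho$ and the single prime $\fl$, with $\delta_\fl=\deg(u_0)$. Using \eqref{eq:rho} and \eqref{eq:small}, we get
\[
\frac{\lambda_\fl}4\le\lambda_\fl\cdot\frac9{16}\cdot\frac{\deg(\rho)}{\deg(u_0)}
\le c\big(\eta(\rho)+\deg(\rho)\eta(L)\big)\le3c\kappa\le\frac{3\lambda_\fl}{13},
\]
which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
We may assume that $B\ge1$. Let $e_0$ bound the ramification indices on $\Sigma$. Suppose that $P\in A(F)$ has $\hh(P)\le B$ and that a good prime $\p\in\Sigma$ ramifies in $K(P)$. Take $\tau\ne1$ in the inertia group, which is the same for all places above $\p$. The point $Q=\tau P-P$ is nonzero and reduces to $0$ at all these places. Write $Q=(1:t_1:\dots:t_r)$ and choose $t_a\ne0$. Then $|t_a|_v\le|\varpi|_v^{1/e_0}$ for all $v$ above $\p$, so
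\[
\lambda_\p/e_0\le h(t_a)\le h(Q)\le4B+c_0 .
\]
This leaves finitely many possibilities for $\p$, independently of $P$.

Remove these primes and the primes that are not good from $\Sigma$. The remaining set still has infinite weight, so we can choose $\fl$ and $S$ inside it as in Theorem~\ref{thm:main}. Every point of $A(F)$ of height at most $B$ then lies in $A(K^S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Suppose that $P_1,P_2,\dots$ belong to the set and are distinct modulo torsion. By a diagonal argument we may assume that each prime is either ramified in $K(P_i)$ for all large $i$, or unramified in $K(P_i)$ for all large $i$. The sum of $1/N\p$ over primes of the first kind is at most $t$, while the sum over all primes diverges. So the primes of the second kind have infinite weight, and we can choose $\fl$ and $S$ among them as in Theorem~\ref{thm:main}. Then $P_i\in A(K^S)$ for all large $i$, which contradicts that theorem.
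\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyc}]
If $\varphi(n)\ge\delta n$, then $\sum_{p\mid n}1/p\le\log(1/\delta)$. So Theorem~\ref{thm:family} applies with any $t>0$ that is at least $[K:\Q]\log(1/\delta)$. By Ribet's theorem \cite{Rib}, $A$ has only finitely many torsion points over the field generated over $K$ by all roots of unity.
\end{proof}

\section{Sharpness}\label{sec:sharp}

Theorem~\ref{thm:field} does not follow from a Northcott property of the field or from finite generation. The maximal abelian pro-$2$ extension of $\Q$ contains infinitely many roots of unity. It also contains all quadratic fields, so every elliptic curve over $\Q$ has infinite rank over it \cite{FJ}.

We must work modulo torsion in general. If $E$ is an elliptic curve with complex multiplication defined over $K$, then $K(E[2^\infty])$ is abelian over $K$ and ramified at finitely many primes. If $A(F)$ has finite torsion, then Theorem~\ref{thm:field} gives finiteness outright. By a theorem of Zarhin \cite{Zar}, this is the case whenever $A$ is geometrically simple without complex multiplication.

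The word ``abelian'' in the hypothesis on $F$ cannot be replaced by ``metabelian''. Take $E$ as above, with a non-torsion point $P\in E(K)$, and adjoin all points $P'$ with $2^kP'=P$ for some $k$. The resulting extension is metabelian and ramified at finitely many primes, and $E$ has points of height $4^{-k}\hh(P)$ over it for every $k$.

The results are also false for the multiplicative group. The numbers $1+\zeta$ with $\zeta\in\mu_{3^\infty}$ have height at most $\log2$. They take infinitely many absolute values, so they lie in infinitely many classes modulo roots of unity.

Our proof leaves open whether $A(K^{\ab})$ has only finitely many points of bounded height modulo torsion. By Theorem~\ref{thm:main}, in any sequence of counterexamples the primes that are eventually unramified must satisfy $\sum\log N\p/N\p<\infty$.

\end{document}
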